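\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}
\newcommand{\FF}{\mathbb F}
\newcommand{\EE}{\mathbb E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\actson}{\curvearrowright}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Classification of Mixing Gaussian Actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the mixing Gaussian actions of an arbitrary countably infinite group up to isomorphism. Split the underlying orthogonal representation into a part singular with respect to the regular representation and a part contained in a multiple of it. A free mixing Gaussian action remembers the first part exactly, and remembers of the second only whether it is zero. Moreover, every isomorphism is linear on the singular part. We assume no amenability, soficity, rate of mixing, or regularity of the isomorphism. The proof combines a filtration by rates of decay of matrix coefficients, which every isomorphism preserves, with the standard form of a von Neumann algebra.
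\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the isomorphism problem for Gaussian actions. The classical invariants of a probability measure-preserving action are its Koopman representation and its entropy. Entropy classifies the Bernoulli shifts of an infinite amenable group \cite{OW}. After the introduction of sofic entropy by Bowen and Kerr--Li \cite{Bow10,KL}, this classification was extended to all infinite sofic groups (see \cite{Bow12,Sew}).

Gaussian actions form a much larger family. Every orthogonal representation $\rho$ of a countable group $\Gamma$ gives an action $\Gamma\actson(X_\rho,\mu_\rho)$, and the left regular representation $\lambda$ gives the Bernoulli shift $[0,1]^\Gamma$. The basic question is how much of $\rho$ can be recovered from the action. For $\Gamma=\ZZ$ it goes back at least to Vershik \cite{Ver}. Rigidity is known there for very thin spectral measures by the theorem of Foia\c s--Str\u atil\u a \cite{FS}, and more generally for the automorphisms whose ergodic self-joinings are Gaussian, studied by Lema\'nczyk--Parreau--Thouvenot \cite{LPT}. For nonamenable groups, Boutonnet \cite{Bou12} distinguished certain mixing Gaussian actions from generalized Bernoulli shifts. He also showed in \cite{Bou13} that for ICC groups with property (T), the classification of the crossed products reduces to that of the actions.

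Hayes \cite{Hay} computed the sofic entropy of Gaussian actions in terms of the decomposition
\[\rho=\rho_s\oplus\rho_a .\]
Here $\rho_s$ is \emph{singular}, meaning that it has no nonzero intertwiner to $\lambda$, and $\rho_a$ embeds into $\lambda^{\oplus\infty}$. Unless the entropy is $-\infty$, it is $0$ when $\rho_a=0$ and $\infty$ otherwise. So entropy records whether $\rho_a$ vanishes, and it gives almost no information about $\rho_s$. We show that in the mixing case all of $\rho_s$ is an invariant, and that this completes the classification. Recall that $\rho$ is \emph{mixing} if its matrix coefficients vanish at infinity. This holds exactly when $X_\rho$ is mixing.

\begin{theorem}\label{T:main}
Let $\Gamma$ be a countably infinite group, and let $\rho,\pi$ be mixing orthogonal representations of $\Gamma$ on separable Hilbert spaces. The Gaussian actions $X_\rho$ and $X_\pi$ are isomorphic if and only if all of the following hold:
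\begin{enumerate}
\item[(i)] $\rho_s\cong\pi_s$;
\item[(ii)] $\rho_a$ and $\pi_a$ are both zero or both nonzero;
\item[(iii)] $\ker\rho=\ker\pi$.
\end{enumerate}
\end{theorem}

Condition (iii) follows from the other two when $\Gamma$ has no nontrivial finite normal subgroup. Every countably infinite group has nonzero singular mixing representations, by a theorem of Fig\`a-Talamanca \cite{FT}. The main content of Theorem \ref{T:main} is the necessity of (i), which we prove in a stronger form.

\begin{theorem}\label{T:linear}
Let $\rho,\pi$ be as in Theorem \ref{T:main}, acting on $H,K$. Let $x\colon H\to L^2(X_\rho)$ and $y\colon K\to L^2(X_\pi)$ be the canonical Gaussian processes. For every isomorphism $\Phi\colon X_\rho\to X_\pi$ there is an equivariant isometry $U$ from $K_s$ onto $H_s$ with
\[y(\xi)\circ\Phi=x(U\xi)\quad\text{for all }\xi\in K_s .\]
\end{theorem}

We mention two consequences.

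\begin{cor}\label{C:structure}
Let $\rho$ be mixing and singular.
\begin{enumerate}
\item[(a)] Every automorphism of $X_\rho$ commuting with $\Gamma$ is induced by an orthogonal operator commuting with $\rho$.
\item[(b)] Every decomposition of $X_\rho$ as a direct product of two actions is induced by a decomposition $\rho=\rho_1\oplus\rho_2$.
\end{enumerate}
\end{cor}

\begin{cor}\label{C:factors}
Let $\Gamma$ be an infinite ICC group with property (T), and let $\Lambda$ be any countably infinite group. Let $\rho,\pi$ be faithful mixing representations of $\Gamma,\Lambda$. Then $L^\infty(X_\rho)\rtimes\Gamma\cong L^\infty(X_\pi)\rtimes\Lambda$ if and only if there is an isomorphism $\delta\colon\Gamma\to\Lambda$ with $\rho_s\cong\pi_s\circ\delta$, and $\rho_a,\pi_a$ are both zero or both nonzero.
\end{cor}

Let us outline the proof of Theorem \ref{T:linear}. We expand $y(\xi)\circ\Phi$ in the Wiener chaos of $x$ and must show that the terms of order at least two vanish. We first sort the vectors of any representation by how fast their matrix coefficients decay, using a family of norms resembling the Gowers $U^2$ norm. Rapid decay survives tensor products. It follows, in an ultrapower, that the slowly decaying parts of $x$ and of $y$ generate the same $\sigma$-algebra, at every threshold. Conditioning on this $\sigma$-algebra produces a bounded equivariant field of operators from $K$ to $H$. We prove separately that over a mixing action such a field is constant on $K_s$. This removes the terms of the expansion in which one tensor factor decays faster than all the others. The remaining terms vanish because tensoring with a mixing vector strictly improves decay.

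For $\Gamma=\ZZ$, the statement about fields corresponds to the fact that a singular measure is singular to almost all of its translates, when the translation is drawn from a measure whose Fourier coefficients tend to zero. Results of this kind are due to Host--M\'ela--Parreau \cite{HMP}, and related ones underlie Host's theorem on multiple mixing \cite{Host}. For general groups we replace Fourier analysis by modular theory and an exchangeability argument in the manner of de Finetti.

Theorem \ref{T:linear} has an easy proof if some tensor power of $\rho$ embeds into $\lambda^{\oplus\infty}$. The expansion of $y(\xi)\circ\Phi$ is then finite for $\xi\in K_s$, and a polynomial of degree at least two in Gaussian variables is never Gaussian. In general there is no bound on the degree, and $\rho$ may be contained in its own tensor square. One might instead compare the amounts of information carried by $x$ and $y$. But over a nonamenable group a factor can carry more information than its source, as Ornstein and Weiss discovered \cite{OW}, and this happens even for singular Gaussian actions (see Section \ref{S:class}). Our proof therefore uses the inverse of $\Phi$ in an essential way. We do not know whether the conclusion of Theorem \ref{T:linear}, with $U$ an embedding, holds for all factor maps.

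\section{Preliminaries on Gaussian Actions and Ultrapowers}

Throughout, $\Gamma$ is countably infinite. Representations are orthogonal, and Hilbert spaces other than ultrapowers are separable. We write $g\xi$ for the action on vectors. An \emph{intertwiner} is a bounded equivariant operator.

The decomposition $\rho=\rho_s\oplus\rho_a$ is established in \cite[Section 4.3]{Hay}. It is also shown there that $\rho$ is singular if and only if its complexification is. Call a vector $w$ \emph{Bessel} if $\|\sum_g a(g)gw\|\le C\|a\|_2$ for some $C$ and all finitely supported $a$. Equivalently, $\zeta\mapsto(\ip{\zeta,gw})_g$ is an intertwiner into $\ell^2(\Gamma)$. Hence:
\begin{equation}\label{E:bessel}
\text{a Bessel vector is orthogonal to every singular subrepresentation.}
\end{equation}

The Gaussian action of a representation $\rho$ on $H$ comes with an equivariant linear isometry $x\colon H\to L^2(X_\rho)$. Each $x(h)$ is a centered Gaussian variable, and these variables generate the $\sigma$-algebra. This determines the action up to isomorphism. We have $X_{\rho\oplus\pi}\cong X_\rho\times X_\pi$, and $X_{\lambda^{\oplus\infty}}\cong[0,1]^\Gamma$. The action has the same kernel as $\rho$. It is free when $\rho$ is faithful, because $x(gh-h)$ is almost surely nonzero when $gh\ne h$.

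We use the Wiener chaos decomposition \cite{Jan}. Write $H^{\odot k}\subseteq H^{\otimes k}$ for the symmetric tensors. There are equivariant isometries $I_k\colon H^{\odot k}\to L^2(X_\rho)$, with $I_1=x$, such that
\[L^2(X_\rho)=\bigoplus_{k\ge0}I_k(H^{\odot k}).\]
Let $P$ be the projection onto a closed subspace $V$, and let $\cF$ be the $\sigma$-algebra generated by $x(V)$. Then
\begin{equation}\label{E:cond}
\EE[I_k(\zeta)\mid\cF]=I_k(P^{\otimes k}\zeta).
\end{equation}
If $h\perp V$ and $f\in V^{\odot(k-1)}$, then $x(h)$ is independent of $\cF$, the product $x(h)I_{k-1}(f)$ lies in the $k$th chaos, and
\begin{equation}\label{E:product}
\ip{I_k(\zeta),\,x(h)I_{k-1}(f)}=\sqrt k\,\ip{\zeta,h\otimes f}.
\end{equation}

Fix a nonprincipal ultrafilter $\cU$ on $\NN$. The ultrapower $H^\cU$ consists of the bounded sequences in $H$, modulo those tending to zero along $\cU$. It contains $H$ as the constant sequences. Bounded operators extend to ultrapowers coordinatewise, and
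\[H^\cU\otimes L^\cU\subseteq(H\otimes L)^\cU .\]

Let $X$ be a probability space, and let $\widetilde X$ be its ultrapower, so that $L^\infty(\widetilde X)$ is the tracial ultrapower of $L^\infty(X)$. Then $L^2(\widetilde X)$ is a closed subspace of $L^2(X)^\cU$. It contains $L^2(X)$ and all sequences bounded in $L^4$, and joint laws in it are ultralimits of joint laws. A sequence of $\sigma$-algebras $\cB_n$ on $X$ gives a $\sigma$-algebra $\cB$ on $\widetilde X$ with
\[\EE[(f_n)\mid\cB]=(\EE[f_n\mid\cB_n]).\]
A Gaussian process $x\colon H\to L^2(X)$ extends coordinatewise to a Gaussian process $x\colon H^\cU\to L^2(\widetilde X)$. The maps $I_k$ for the extension are the coordinatewise extensions of the original ones.

\section{Equivariant Fields of Operators}

\begin{definition}
Let $\Gamma\actson(Z,\nu)$ be a measure-preserving action on a standard probability space, and let $K,H$ be representations. An \emph{equivariant field} from $K$ to $H$ over $Z$ is a bounded, weakly measurable map $A\colon Z\to B(K,H)$ such that $A(gz)=gA(z)g^{-1}$ almost everywhere, for each $g\in\Gamma$.
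\end{definition}

The regular representation has many such fields. For example, one can multiply on $\ell^2(\Gamma)$ by $g\mapsto\phi(g^{-1}z)$, for $\phi\in L^\infty(Z)$. The next theorem shows that over a mixing action, a singular representation has only the constant ones.

\begin{theorem}\label{T:field}
If $\Gamma\actson(Z,\nu)$ is mixing and $K$ is singular, then every equivariant field from $K$ to $H$ over $Z$ is almost everywhere constant.
\end{theorem}

We recall what we need about the standard form of a von Neumann algebra $M$ from \cite{Haa}. The algebra acts normally on a Hilbert space $L^2(M)$, which carries a conjugation $J$ with $JMJ=M'$, and a positive cone. Each normal state $\varphi$ is given by a unique vector $\Omega$ in the cone, and $J\Omega=\Omega$. Each automorphism of $M$ is implemented by a unique unitary that preserves the cone and commutes with $J$. If $s$ is the support of $\varphi$, then $sJsJL^2(M)$ is the standard form of $sMs$, and $\Omega$ is cyclic and separating there. Let $\Delta$ be its modular operator. For self-adjoint $f\in M$ and $a=sfs$ we have
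\[\ip{fJfJ\Omega,\Omega}=\ip{Ja\Omega,a\Omega}=\|\Delta^{1/4}a\Omega\|^2 .\]
Consequently
\begin{equation}\label{E:modular}
\ip{fJfJ\Omega,\Omega}=0\quad\Longrightarrow\quad sfs=0 .
\end{equation}

\begin{lemma}\label{L:diagonal}
Let $Z$ be mixing, let $K$ be singular, and let $C$ be an equivariant field from $K$ to $K$ over $Z$. For each $\xi\in K$, the function $z\mapsto\ip{C(z)\xi,\xi}$ is almost everywhere constant.
\end{lemma}

\begin{proof}
Complexify $K$, and assume that $\|\xi\|=1$. Let $M$ be the von Neumann algebra on $L^2(Z^\NN;K)$ generated by $L^\infty(Z^\NN)$ and the unitaries
\[(u_gf)(z_1,z_2,\dots)=g\,f(g^{-1}z_1,g^{-1}z_2,\dots).\]
Regard $\xi$ as a constant function. Let $\varphi$ be its vector state on $M$, and let $\Omega\in L^2(M)$ represent $\varphi$. Since $\ip{u_g\Omega,\Omega}=\ip{g\xi,\xi}$, the representation of $\Gamma$ generated by $\Omega$ is singular.

Each finitely supported permutation of $\NN$ induces an automorphism of $M$ that fixes $\varphi$ and every $u_g$. Let $\mathcal E\subseteq L^2(M)$ be the space of vectors fixed by the unitaries implementing all these automorphisms. Then $\Omega\in\mathcal E$, and $\mathcal E$ is invariant under each $u_g$.

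Fix a real function $\phi$ on $Z$ with mean zero and $|\phi|\le1$. For $\psi\in L^\infty(Z)$, let $\psi_i\in M$ be multiplication by $\psi(z_i)$. For real $\psi$ set
\[b_n(\psi)=\frac1n\sum_{i=1}^n\psi_i\,J\phi_iJ .\]
These operators are self-adjoint and commute with one another. If $w\in\mathcal E$, the inner product of $\psi_iJ\phi_iJw$ and $\psi_jJ\phi_jJw$ depends only on whether $i=j$. So $b_n(\psi)w$ is a Cauchy sequence, and its limit $b(\psi)w$ lies in $\mathcal E$. This defines commuting self-adjoint operators $b(\psi)$ on $\mathcal E$, which depend linearly on $\psi$. Since $u_g$ commutes with $JMJ$,
\[u_g\,b(\psi)\,u_g^*=b(g\psi).\]
By Cauchy--Schwarz, $b_n(\psi)^2\le\frac1n\sum_{i\le n}\psi_i^2$. By the law of large numbers, the right side converges ultraweakly to the scalar $\|\psi\|_2^2$. Therefore
\begin{equation}\label{E:bbound}
\|b(\psi)\|\le\|\psi\|_2 .
\end{equation}

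Fix $\varepsilon>0$. Let $p=1_{(\varepsilon,\infty)}(|b(\phi)|)$ and $p_g=u_gpu_g^*$. Suppose that $F\subseteq\Gamma$ is finite and that the commuting projections $p_g$, $g\in F$, have nonzero product. Then, for some choice of signs, $\sum_{g\in F}\pm b(g\phi)$ has norm at least $\varepsilon|F|$. By mixing, the set $E=\{g:|\ip{g\phi,\phi}|>\varepsilon^2/2\}$ is finite. So \eqref{E:bbound} gives
\[\varepsilon^2|F|^2\le\Big\|\sum_{g\in F}\pm g\phi\Big\|_2^2\le\frac{\varepsilon^2}2|F|^2+|E|\,|F| .\]
Thus $|F|\le N:=2|E|/\varepsilon^2$, and so $\sum_gp_g\le N$. For $w\in p\mathcal E$ and $w'\in\mathcal E$ we get
\[\sum_g|\ip{w',u_gw}|^2\le\|w\|^2\sum_g\|p_gw'\|^2\le N\|w\|^2\|w'\|^2 .\]
So every vector of $p\mathcal E$ is Bessel, and $p\Omega=0$ by \eqref{E:bessel}. As $\varepsilon$ was arbitrary, $b(\phi)\Omega=0$. Hence
\[\ip{\phi_1J\phi_1J\Omega,\Omega}=\ip{b(\phi)\Omega,\Omega}=0 .\]
By \eqref{E:modular}, $s\phi_1s=0$, where $s$ is the support of $\varphi$.

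Now return to $L^2(Z^\NN;K)$. There $s$ is the projection onto $\overline{M'\xi}$. By equivariance, the operator $C(z_1)$ commutes with $M$. So the range of $s$ contains both $\xi$ and $C(z_1)\xi$, and
\[\int\phi(z)\ip{C(z)\xi,\xi}\,d\nu(z)=\ip{s\phi_1s\,C(z_1)\xi,\xi}=0 .\]
This holds for every such $\phi$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:field}]
Let $A$ be an equivariant field. Its integral is an intertwiner, so we may subtract it and assume that $\int A\,d\nu=0$. Apply Lemma \ref{L:diagonal} to the field $A(z')^*A(z)$ over the mixing action $Z\times Z$. For each $\xi\in K$, the function $\ip{A(z)\xi,A(z')\xi}$ is constant. Its integral is zero, so it vanishes. Therefore
\[\Big\|\int A(z)\xi\otimes A(z)\xi\,d\nu(z)\Big\|^2=\iint\ip{A(z)\xi,A(z')\xi}^2\,d\nu(z)\,d\nu(z')=0 .\]
Pairing the integral on the left with $h\otimes h$ shows that $\ip{A(z)\xi,h}=0$ almost everywhere, for each $h\in H$. By separability, $A=0$.
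\end{proof}

\section{Isomorphisms of Gaussian Actions}

\subsection{Rates of Decay}

\begin{definition}
For a vector $\xi$ in a representation $H$ and $n\in\NN$, set
\[\|\xi\|_n=\sup_a\Big(\sum_{g,g'\in\Gamma}a(g)a(g')\ip{g\xi,g'\xi}^2\Big)^{1/4}.\]
The supremum is over all $a\colon\Gamma\to[0,\infty)$ with $\|a\|_2\le1$ that are supported on at most $n$ elements.
\end{definition}

Slow growth of $\|\xi\|_n$ in $n$ reflects rapid decay of $\ip{g\xi,\xi}$.

\begin{lemma}\label{L:norm}
The function $\|\cdot\|_n$ is a $\Gamma$-invariant norm with $\|\xi\|\le\|\xi\|_n\le n^{1/4}\|\xi\|$. Moreover:
\begin{enumerate}
\item[(a)] $\|T\xi\|_n\le\|T\|\,\|\xi\|_n$ for every intertwiner $T$;
\item[(b)] $\|h\otimes l\|_n\le\|h\|_n\|l\|$;
\item[(c)] if $l$ is a unit vector in a mixing representation and $\varepsilon>0$, then there is a $C$ such that for all $h$ and $n$,
\[\|h\otimes l\|_n^4\le\varepsilon^2\|h\|_n^4+C\|h\|^4 .\]
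\end{enumerate}
\end{lemma}

\begin{proof}
For fixed $a$, the quantity inside the supremum is the Schatten $4$-norm of the operator $\ell^2(\Gamma)\to H$ given by $\delta_g\mapsto a(g)^{1/2}g\xi$. This gives the triangle inequality and (a). Invariance follows by translating $a$ on the right. The two-sided bound and (b) are immediate from the definition.

For (c), the set $E=\{g:|\ip{l,gl}|>\varepsilon\}$ is finite. The pairs with $g^{-1}g'\notin E$ contribute at most $\varepsilon^2\|h\|_n^4$ to the sum. The other pairs contribute at most $|E|\,\|h\|^4$, because $\sum_ga(g)a(gg_0)\le1$ for each $g_0$.
\end{proof}

\begin{definition}
A \emph{rate} is a sequence $r=(r_n)$ of positive numbers. Let $H[r]\subseteq H^\cU$ be the closure of the set of bounded sequences $(h_n)$ with
\[\lim_{\cU}\|h_n\|_n/r_n<\infty .\]
Define $H[r^-]$ in the same way, with this limit required to be zero. A \emph{cut} $c$ is one of the symbols $r$ or $r^-$. We write $Q_c$ for the orthogonal projection of $H^\cU$ onto $H[c]$, and $P_c=1-Q_c$. We use the same letters for every representation.
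\end{definition}

Note that there are two operators on $(H^\cU)^{\otimes k}$ to keep apart. One is $P_c^{\otimes k}$. The other is the projection $P_c$ of the representation $H^{\otimes k}$, which takes values in $(H^{\otimes k})^\cU$.

\begin{lemma}\label{L:cuts}
Let $H,L$ be representations, let $c$ be a cut, and let $r$ be a rate.
\begin{enumerate}
\item[(a)] $P_c$ commutes with $\Gamma$, and $TP_c=P_cT$ for every intertwiner $T\colon H\to L$.
\item[(b)] If $h\in H[c]$ and $l\in L^\cU$, then $h\otimes l\in(H\otimes L)[c]$.
\item[(c)] If $\lim_\cU r_n=\infty$, $L$ is mixing, and $\zeta\in H\otimes L$, then $(Q_r\otimes1)\zeta\in(H\otimes L)[r^-]$.
\item[(d)] If $\lim_\cU r_n<\infty$, then Bessel vectors span a dense subspace of $H[r]\otimes H[r]\otimes L^\cU$.
\end{enumerate}
\end{lemma}

\begin{proof}
The spaces $H[c]$ are $\Gamma$-invariant. By Lemma \ref{L:norm}(a), $T$ maps $H[c]$ into $L[c]$, and $T^*$ maps $L[c]$ into $H[c]$. This gives (a). Part (b) follows from Lemma \ref{L:norm}(b).

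For (c), it is enough to treat $\zeta=h\otimes l$ with $\|l\|=1$. Approximate $Q_rh$ by a bounded sequence $(h_n)$ with $\|h_n\|_n\le Mr_n$. By Lemma \ref{L:norm}(c),
\[\lim_\cU\|h_n\otimes l\|_n^4/r_n^4\le\varepsilon^2M^4\]
for every $\varepsilon>0$. So the limit is zero.

For (d), suppose that $h=(h_n)$ and $h'=(h_n')$ satisfy $\|h_n\|_n,\|h_n'\|_n\le M$. Such sequences are dense in $H[r]$. Let $l\in L^\cU$ be a unit vector. For finitely supported $a$ with $\|a\|_2\le1$,
\[\Big\|\sum_ga(g)\,g(h\otimes h'\otimes l)\Big\|^2\le\sum_{g,g'}|a(g)a(g')|\,\frac{\ip{gh,g'h}^2+\ip{gh',g'h'}^2}{2}\le M^4 .\qedhere\]
\end{proof}

The next lemma says that the chain of projections $Q_c$ has no jumps other than those of the form $Q_r-Q_{r^-}$.

\begin{lemma}\label{L:chain}
Let $v_1,v_2,\dots\in H$ satisfy $\sum_i\|v_i\|^2=1$, and let $m\ge2$. There are projections
\[0=Q^0\le Q^1\le\dots\le Q^p=1\]
on $H^\cU$ with the following properties. Each $Q^j$ with $0<j<p$ equals $Q_c$ for some cut $c$. For each $j$, either $Q^{j-1}=Q_{r^-}$ and $Q^j=Q_r$ for some rate $r$, or else
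\[\|(Q^j-Q^{j-1})v_i\|^2\le1/m\quad\text{for all }i .\]
\end{lemma}

\begin{proof}
Let $v=(v_i)\in H^{\oplus\infty}$, and put
\[d_n(t)=\inf\{\|v-v'\|:\|v'\|_n\le t\}.\]
This function is nonincreasing. It is continuous, as one sees by rescaling $v'$. It equals $1$ at $t=0$ and vanishes for large $t$. For $0<j<m$, let $r^j_n$ be the least $t$ with $d_n(t)^2=1-j/m$. Computing the distance from $v$ to $H^{\oplus\infty}[r^j]$ and to $H^{\oplus\infty}[(r^j)^-]$ gives
\[\|Q_{(r^j)^-}v\|^2\le j/m\le\|Q_{r^j}v\|^2 .\]

We have $r_n^j\le r_n^{j+1}$. If $\lim_\cU r^j_n/r_n^{j+1}>0$, the two rates define the same pair of projections in every representation. Otherwise $Q_{r^j}\le Q_{(r^{j+1})^-}$, and the difference $R$ of these two projections satisfies $\|Rv\|^2\le1/m$. The same bound holds for $R=Q_{(r^1)^-}$ and for $R=1-Q_{r^{m-1}}$.

List the corresponding projections on $H^\cU$ in increasing order, using each repeated pair once. The coordinate maps $H^{\oplus\infty}\to H$ are intertwiners of norm one. So Lemma \ref{L:cuts}(a) gives $\|Rv_i\|\le\|Rv\|$.
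\end{proof}

\subsection{A Filtration Preserved by Isomorphisms}

Let $\rho,\pi$ be representations on $H,K$, and fix an isomorphism between $X_\rho$ and $X_\pi$. Identifying the two spaces, we get one action $\Gamma\actson X$ with two equivariant Gaussian processes
\[x\colon H\to L^2(X),\qquad y\colon K\to L^2(X).\]
Each of them generates the $\sigma$-algebra of $X$. Expand $y$ in the Wiener chaos of $x$:
\begin{equation}\label{E:expansion}
y(\xi)=\sum_{k\ge1}I_k(T_k\xi).
\end{equation}
The maps $T_k\colon K\to H^{\otimes k}$ are intertwiners with values in the symmetric tensors.

Extend $x$ and $y$ to the ultrapower $\widetilde X$. For a cut $c$, let $\cF_c^x$ be the $\sigma$-algebra on $\widetilde X$ generated by the variables $x(P_ch)$, $h\in H$. Define $\cF_c^y$ in the same way from $y(P_c\xi)$, $\xi\in K$. The following result uses neither mixing nor singularity.

\begin{proposition}\label{P:filtration}
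For every cut $c$ we have $\cF_c^x=\cF_c^y$ modulo null sets. Moreover,
\begin{equation}\label{E:legs}
P_cT_k\xi=P_c^{\otimes k}T_k\xi\quad\text{for all }\xi\in K,\ k\ge1 .
\end{equation}
\end{proposition}

\begin{proof}
We drop the subscript $c$. Write $\EE^x$ and $\EE^y$ for the conditional expectations onto $\cF^x$ and $\cF^y$.

Fix $h\in H$, and represent $Qh$ by a sequence $(h_n)$. If $Qh=0$, take $h_n=0$. Let $\Pi_n$ be the projection onto $\RR h_n$. Let $\cB_n$ be generated by the variables $x(u)$ with $u\perp h_n$, and let $\cB$ be the resulting $\sigma$-algebra on $\widetilde X$. We claim that
\begin{equation}\label{E:inclusion}
\cF^y\subseteq\cB .
\end{equation}

Let $\xi\in K$, and represent $P\xi$ by $(\eta_n)$. By Lemma \ref{L:cuts}(a), the sequence $(T_k\eta_n)$ represents $PT_k\xi$. So it is orthogonal to $H^{\otimes k}[c]$. On the other hand,
\[(\Pi_n\otimes1)T_k\eta_n=h_n\otimes l_n\]
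with $(l_n)$ bounded along $\cU$. By Lemma \ref{L:cuts}(b), this sequence belongs to $H^{\otimes k}[c]$. Therefore
\[\lim_\cU\|(\Pi_n\otimes1)T_k\eta_n\|^2=\lim_\cU\ip{h_n\otimes l_n,T_k\eta_n}=0 .\]
Next fix $k_0$, and apply Lemma \ref{L:cuts}(a) to the intertwiner $\bigoplus_{k>k_0}T_k$. This gives
\[\lim_\cU\sum_{k>k_0}\|T_k\eta_n\|^2\le\sum_{k>k_0}\|T_k\xi\|^2 .\]
By \eqref{E:cond} and the symmetry of $T_k\eta_n$,
\[\big\|y(\eta_n)-\EE[y(\eta_n)\mid\cB_n]\big\|^2\le\sum_{k\le k_0}k\,\|(\Pi_n\otimes1)T_k\eta_n\|^2+\sum_{k>k_0}\|T_k\eta_n\|^2 .\]
Take the limit along $\cU$, and then let $k_0\to\infty$. We find that $y(P\xi)$ is $\cB$-measurable, which proves \eqref{E:inclusion}.

The variable $x(Ph)$ is measurable with respect to both $\cB$ and $\cF^x$, while $x(Qh)$ is independent of each of them. So for $f=e^{ix(h)}$,
\[\EE[f\mid\cB]=e^{-\|Qh\|^2/2}e^{ix(Ph)}=\EE^xf .\]
Together with \eqref{E:inclusion}, this gives
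\[\EE^yf=\EE^y\EE^xf .\]
As $h$ varies, these functions $f$ span a dense subspace of $L^2(X)$. So the identity holds for all $f\in L^2(X)$, and in particular $\|\EE^yf\|\le\|\EE^xf\|$.

Since $y$ also generates the $\sigma$-algebra of $X$, we may exchange the roles of $x$ and $y$. Thus $\|\EE^y\EE^xf\|=\|\EE^yf\|=\|\EE^xf\|$. It follows that
\[\EE^xf=\EE^yf\quad\text{for all }f\in L^2(X).\]
Taking $f=x(h)$ and $f=y(\xi)$ shows that $\cF^x=\cF^y$. The second choice also gives, by \eqref{E:cond},
\[y(P\xi)=\sum_kI_k(P^{\otimes k}T_k\xi).\]
The $k$th chaos coefficient of the left side, computed coordinatewise, is $T_kP\xi=PT_k\xi$. This proves \eqref{E:legs}.
\end{proof}

\subsection{Linearity on the Singular Part}

We keep the notation of the last subsection, and now assume that $\rho$ and $\pi$ are mixing.

\begin{lemma}\label{L:onetop}
For every cut $c$, every $\xi\in K_s$, and every $k\ge2$,
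\[(Q_c\otimes P_c^{\otimes(k-1)})\,T_k\xi=0 .\]
\end{lemma}

\begin{proof}
Again drop the subscript $c$, and let $\cF=\cF^x=\cF^y$. The space $V=\overline{PH}$ is separable and invariant. It is the closure of the image of $H$ under an intertwiner, so it is mixing. Thus $\cF$ defines a mixing action $Z=X_V$ on a standard probability space.

For $\xi\in K_s$ and $h\in H$, put
\[B(\xi,h)=\EE[\,y(Q\xi)\,x(Qh)\mid\cF\,].\]
The variable $y(Q\xi)$ is independent of $\cF^y$, and $x(Qh)$ is independent of $\cF^x$. Since both $\sigma$-algebras equal $\cF$, the conditional Cauchy--Schwarz inequality gives
\[|B(\xi,h)|\le\|\xi\|\,\|h\|\quad\text{almost everywhere.}\]
The map $B$ is bilinear and equivariant. By separability, there is an equivariant field $A$ from $K_s$ to $H$ over $Z$ with $B(\xi,h)(z)=\ip{A(z)\xi,h}$. By Theorem \ref{T:field}, each $B(\xi,h)$ is constant.

The variable $y(P\xi)$ is $\cF$-measurable, and $x(Qh)$ is centered and independent of $\cF$. So we may replace $y(Q\xi)$ by $y(\xi)$ in the definition of $B$. Let $f\in V^{\odot(k-1)}$. Since $k\ge2$, the $\cF$-measurable variable $I_{k-1}(f)$ has mean zero. By \eqref{E:product},
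\[0=\EE[B(\xi,h)I_{k-1}(f)]=\EE[y(\xi)\,x(Qh)\,I_{k-1}(f)]=\sqrt k\,\ip{T_k\xi,Qh\otimes f}.\]
The vector $(Q\otimes P^{\otimes(k-1)})T_k\xi$ lies in $\overline{QH}\otimes V^{\odot(k-1)}$, and we have shown that it is orthogonal to this space.
\end{proof}

\begin{lemma}\label{L:jump}
For every rate $r$, every $\xi\in K_s$, and every $k\ge2$,
\[(R\otimes R\otimes P_{r^-}^{\otimes(k-2)})\,T_k\xi=0,\qquad\text{where }R=Q_r-Q_{r^-}.\]
\end{lemma}

\begin{proof}
Put $\zeta=T_k\xi$. Suppose first that $\lim_\cU r_n<\infty$. The vector $\zeta$ generates a singular representation. So Lemma \ref{L:cuts}(d) and \eqref{E:bessel} give $(Q_r\otimes Q_r\otimes1)\zeta=0$, which is more than we need.

Now suppose that $\lim_\cU r_n=\infty$. Since $R=Q_rP_{r^-}$, equation \eqref{E:legs} gives
\[\|(R\otimes P_{r^-}^{\otimes(k-1)})\zeta\|^2=\ip{P_{r^-}^{\otimes k}\zeta,(Q_r\otimes1)\zeta}=\ip{P_{r^-}\zeta,(Q_r\otimes1)\zeta}.\]
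The representation $H^{\otimes(k-1)}$ is mixing. By Lemma \ref{L:cuts}(c), $(Q_r\otimes1)\zeta$ belongs to $H^{\otimes k}[r^-]$, so the last inner product is zero. Since $R\le P_{r^-}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:linear}]
Fix $\xi\in K_s$ and $k\ge2$, and put $\zeta=T_k\xi$. We show that $\zeta=0$.

Choose vectors $v_i$ with dense linear span in $H$ and $\sum_i\|v_i\|^2=1$. For $m\ge2$, take the chain given by Lemma \ref{L:chain}, and set $R_j=Q^j-Q^{j-1}$. Call $j$ a \emph{jump} if the first alternative of that lemma holds for $j$. Then $\zeta$ is the orthogonal sum of the vectors
\[(R_{j_1}\otimes\dots\otimes R_{j_k})\zeta,\qquad 1\le j_1,\dots,j_k\le p .\]

Consider one such vector, and let $j=\min(j_1,\dots,j_k)$. Recall that $\zeta$ is symmetric. If $j$ occurs only once, the vector is zero by Lemma \ref{L:onetop}, applied to the cut defining $Q^j$. If $j$ occurs more than once and is a jump, the vector is zero by Lemma \ref{L:jump}. In all remaining terms, some index that is not a jump occurs twice. Hence
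\[\|\zeta\|^2\le\binom k2\|D_m\zeta\|^2,\qquad\text{where }D_m=\sum_{j\text{ not a jump}}R_j\otimes R_j\otimes1 .\]
For $l\in H^{\otimes(k-2)}$ we have
\[\|D_m(v_i\otimes v_{i'}\otimes l)\|^2=\sum_{j\text{ not a jump}}\|R_jv_i\|^2\|R_jv_{i'}\|^2\|l\|^2\le\frac{\|l\|^2}m .\]
The operators $D_m$ are projections, and these tensors span a dense subspace of $H^{\otimes k}$. So $D_m\zeta\to0$ as $m\to\infty$, and therefore $\zeta=0$.

By \eqref{E:expansion}, $y(\xi)=x(T_1\xi)$ for $\xi\in K_s$. Thus $U=T_1|_{K_s}$ is an equivariant isometry. Its range is singular, so it lies in $H_s$. Exchanging $x$ and $y$ gives $x(H_s)\subseteq y(K_s)$, so $U$ is onto $H_s$.
\end{proof}

\subsection{The Classification}\label{S:class}

It remains to treat the part $\rho_a$. When $\Gamma$ is amenable and $\rho_a$ is faithful, the next proposition follows from Ornstein--Weiss theory \cite{OW} and the entropy computation in \cite{Hay}. For general groups we recode along a random subset of $\Gamma$ determined by a factor, a device used in \cite{Bow12,Sew}.

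\begin{proposition}\label{P:absorb}
If $\rho$ is faithful and mixing and $\rho_a\ne0$, then $X_\rho\cong X_{\rho_s}\times[0,1]^\Gamma$.
\end{proposition}

\begin{proof}
The regular representation of an infinite group has no irreducible subrepresentation. So $H_a$ contains nonzero, pairwise orthogonal subrepresentations $H_1,H_2,\dots$, each of which embeds into $\lambda$. The kernel of $H_1$ is finite, by mixing. A nontrivial group element acts trivially on $H\ominus H_j$ for at most one $j$. Hence $H\ominus H_j$ is faithful for some $j\ge2$. Write
\[X_\rho=Z\times X_{H_j},\]
where $(Z,\nu)$ is the Gaussian action of $H\ominus H_j$. This action is free and ergodic. Identify $H_j$ with the range of a projection $p$ on $\ell^2(\Gamma)$ commuting with $\lambda$.

Let $\mathcal N$ be the real algebra of equivariant fields from $\ell^2(\Gamma)$ to itself over $Z$. Its complexification is the commutant of $L^\infty(Z)\rtimes\Gamma$ in the standard representation. This is a $\mathrm{II}_1$ factor, with trace $\tau(A)=\int\ip{A(z)\delta_e,\delta_e}\,d\nu$. Choose $S\subseteq Z$ with $0<\nu(S)\le\tau(p)$. Put $S_z=\{g:g^{-1}z\in S\}$, and let $q(z)$ be the projection onto $\ell^2(S_z)$. Then $q\in\mathcal N$ and $\tau(q)=\nu(S)$.

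Take a maximal partial isometry $W\in\mathcal N$ with $W^*W\le q$ and $WW^*\le p$. Suppose that $W^*W\ne q$. Comparing traces gives $WW^*\ne p$. By factoriality, and by taking real or imaginary parts, $(p-WW^*)\mathcal N(q-W^*W)$ contains a nonzero element. Its polar part enlarges $W$, a contradiction. So $W^*W=q$. Conditionally on $z$, the variables
\[\gamma_s=x(W(z)\delta_s),\qquad s\in S_z,\]
are therefore independent standard Gaussians.

Enumerate $\Gamma$ as $g_1=e,g_2,\dots$. Assign each $g\in\Gamma$ to the first $gg_i$ that lies in $S_z$. There is one almost surely, by ergodicity. The elements assigned to a given $s\in S_z$ form a nonempty set, which is ordered by the index $i$. For each $m\in\{1,2,\dots,\infty\}$, fix an isomorphism of measure spaces $\RR\to\RR\times[0,1]^m$, where $\RR$ carries the standard Gaussian measure. If $m$ elements are assigned to $s$, apply this isomorphism to $\gamma_s$. We obtain a Gaussian variable $\gamma_s'$, and a uniform variable $\beta_g$ for each $g$ assigned to $s$. For $h\in H_j$ set
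\[x'(h)=x\big((1-W(z)W(z)^*)h\big)+\sum_{s\in S_z}\ip{W(z)\delta_s,h}\,\gamma_s' .\]

Conditionally on $z$, the process $x'$ has the law of $x|_{H_j}$, and $(\beta_g)$ is an i.i.d.\ uniform family independent of $x'$. Together they determine $x|_{H_j}$. The construction is equivariant, so
\[X_\rho\cong X_\rho\times[0,1]^\Gamma\cong X_{\rho_s\oplus\rho_a\oplus\lambda^{\oplus\infty}} .\]
Finally, $\rho_a\oplus\lambda^{\oplus\infty}\cong\lambda^{\oplus\infty}$, because $\rho_a$ embeds into $\lambda^{\oplus\infty}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Suppose that the actions are isomorphic. Then (iii) is clear, and (i) follows from Theorem \ref{T:linear}. If $\rho_a=0$, then $y(K_s)=x(H)$ generates the whole $\sigma$-algebra. Since $y(K_a)$ is independent of $y(K_s)$, we get $K_a=0$. By symmetry, (ii) holds.

Conversely, assume (i)--(iii). If $\rho_a=\pi_a=0$, then $\rho\cong\pi$. Otherwise the common kernel $N$ is finite, by mixing. The regular representation of $\Gamma/N$ is the $N$-fixed part of $\lambda$, so passing to $\Gamma/N$ does not change the decompositions of $\rho$ and $\pi$. By Proposition \ref{P:absorb}, both actions are isomorphic to $X_{\rho_s}\times[0,1]^{\Gamma/N}$.
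\end{proof}

\begin{proof}[Proof of Corollary \ref{C:structure}]
Part (a) is Theorem \ref{T:linear} with $\pi=\rho$.

For (b), write $X_\rho=Z_1\times Z_2$. For $h\in H$, write
\[x(h)=f_1(z_1)+f_2(z_2)+f_{12}(z_1,z_2),\]
where each term has mean zero in each of its variables. Exchanging the two copies of $Z_1$ is an automorphism of $X_\rho\times X_\rho=X_{\rho\oplus\rho}$. By (a), there are $h',h''\in H$ with
\[f_1(z_1')+f_2(z_2)+f_{12}(z_1',z_2)=x(h')(z_1,z_2)+x(h'')(z_1',z_2').\]
Conditioning on each copy of $X_\rho$ gives $f_2=x(h')$ and $f_1=x(h'')$, and hence $f_{12}=0$. So $H=H_1\oplus H_2$, where $H_i$ consists of the $h$ for which $x(h)$ depends only on $z_i$. The factors $X_{H_i}$ of $Z_i$ together generate $Z_1\times Z_2$. Therefore $Z_i=X_{H_i}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:factors}]
Boutonnet \cite{Bou13} proved the following for a nontrivial mixing Gaussian action of an infinite ICC group with property (T). If its crossed product is isomorphic to that of a free ergodic action of any countable group, then the groups are isomorphic and the actions are conjugate through such an isomorphism. So the two factors are isomorphic if and only if $X_\rho\cong X_{\pi\circ\delta}$ for some isomorphism $\delta\colon\Gamma\to\Lambda$. Now apply Theorem \ref{T:main}.
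\end{proof}

We close with two examples over $\FF_2=A*B$, where $A$ and $B$ are infinite cyclic. The representations $\alpha=\ell^2(\FF_2/A)$ and $\beta=\ell^2(\FF_2/B)$ are singular, since they are spanned by vectors with infinite stabilizers. They are weakly mixing but not mixing.

The first example shows that mixing cannot be weakened to weak mixing in Theorem \ref{T:main}. The actions $X_\alpha$ and $X_{\alpha\oplus\alpha}$ are both isomorphic to $[0,1]^{\FF_2/A}$. But the $A$-fixed vectors form a line in $\alpha$ and a plane in $\alpha\oplus\alpha$.

The second is a version of the Ornstein--Weiss example, and was promised in the introduction. Realize $X_{\alpha\oplus\beta}$ by independent uniform variables $u_v\in\RR/\ZZ$, indexed by the vertices $v$ of the Bass--Serre tree of $A*B$. The sums $u_{gA}+u_{gB}$ along the edges, $g\in\FF_2$, are independent and uniform. So this singular Gaussian action factors onto $X_\lambda$, which has infinite entropy.

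\end{document}
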